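\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}{\operatorname{pr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Dynkin diagrams and Fourier uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine when a nonzero Schwartz function can vanish at all large radii $\sqrt{2m}$ after each of finitely many metaplectic transforms. For a connected integral configuration of transforms, this happens exactly when an associated graph is a Dynkin or affine Dynkin diagram, and Gaussian decay is possible exactly in the Dynkin case. The functions of Radchenko--Viazovska belong to $\widetilde A_1$ and Viazovska's sphere packing function to $\widetilde A_3$; we construct their analogues for every affine diagram.
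\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$. Radchenko and Viazovska \cite{RV} showed that an even Schwartz function on $\R$ is determined by the numbers $f(\sqrt m)$ and $\hat f(\sqrt m)$. There is almost nothing to spare: all but finitely many of these numbers can vanish for a nonzero $f$. Viazovska's solution of the sphere packing problem in $\R^8$ \cite{Vi} rests on a function of the same kind, for which $f$ and $\hat f$ have double zeros at the radii $\sqrt{2m}$, $m\geq 2$. The matching interpolation theorem is in \cite{CKMRV}.

Gerbelli-Gauthier and Venkatesh \cite{GV} derived the first of these results from the action, in the Weil representation, of a lattice in $\mathrm{SL}_2(\R)$ generated by two unipotent elements. They asked about subgroups that are not lattices, and about other semisimple groups. Here we allow any finite integral family of transvections in any symplectic group, and find all families for which functions like the two above exist.

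Fix $d,n\geq1$ and let $\mS$ be the Schwartz space of $(\R^d)^n$. Let $X$ be the real vector space with symplectic basis $x_1,\dots,x_n,\xi_1,\dots,\xi_n$, where $\omega(x_k,\xi_k)=1$. The double cover of $\mathrm{Sp}(X)$ acts on $\mS$ by the Weil representation. A linear combination of the $x_k$ will be called a \emph{position form}; it is a linear map $(\R^d)^n\to\R^d$. Given $0\neq v\in X$, choose $g$ so that $gv$ is a position form. We say that $f$ vanishes on the $m$th \emph{node} of $v$ if $gf$ vanishes on the hypersurface
\[ |(gv)(x)|^2=2m .\]

\begin{definition}
A \emph{solution} for a list $v_1,\dots,v_r$ of nonzero vectors of $X$ is a function $f\in\mS$ that vanishes on the $m$th node of every $v_i$ for all sufficiently large integers $m$. If $k$ proportional vectors in the list share a node, we require vanishing to order $k$ there.
\end{definition}

We say that $f$ has \emph{Gaussian decay} if $|f(x)|+|\hat f(x)|\ll e^{-c|x|^2}$ for some $c>0$.

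\begin{theorem}\label{main}
Suppose that all $\omega(v_i,v_j)$ are integers, and that the graph $\Delta$ on $\{1,\dots,r\}$ with $|\omega(v_i,v_j)|$ edges between $i$ and $j$ is connected.
\begin{itemize}
\item[(a)] If $\Delta$ is a Dynkin diagram ($A_l$, $D_l$, $E_6$, $E_7$, $E_8$), there is a nonzero solution of Gaussian decay.
\item[(b)] If $\Delta$ is an affine Dynkin diagram ($\widetilde A_l$, $\widetilde D_l$, $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$), there are nonzero solutions, but none of them has Gaussian decay.
\item[(c)] For every other $\Delta$, the only solution is zero.
\end{itemize}
\end{theorem}

Thus the answer does not depend on $d$, on the signs of the $\omega(v_i,v_j)$, or on linear relations among the $v_i$. The group generated by the transvections along the $v_i$ need not be free or a lattice. The three cases are the finite, tame and wild cases of the representation theory of quivers.

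The closest earlier result is that of Kulikov, Nazarov and Sodin \cite{KNS}, who treat a function on the line and its Fourier transform, with general nodes on either side of the critical density. See \cite{Ly} for functions of Gaussian decay and \cite{Ad} for density criteria in $\R^d$. From \cite{RaSo, KNS} we take the strategy of proving first that a solution decays very fast. Radchenko and Stoller \cite{RS} obtained non-uniqueness from relations in Hilbert modular groups, and our proof of (a) uses braid relations in the same spirit. The same division of graphs governs groups generated by two multitwists \cite{Le}.

\subsection{Examples}
Take $n=1$. The list $(\sqrt2\,x,\sqrt2\,\xi)$ gives $\widetilde A_1$ and the nodes of \cite{RV}. The list of $a$ copies of $x$ and $b$ copies of $\xi$ asks that $f$ and $\hat f$ vanish to orders $a$ and $b$ at the radii $\sqrt{2m}$. It is affine exactly when $ab=4$, and $a=b=2$ is the case $\widetilde A_3$ of \cite{Vi, CKMRV}. The list $(x,\xi,x+\xi)$ gives $\widetilde A_2$. It asks for simple zeros of $f$, of $\hat f$, and of the Fourier transform of $e^{\pi i|x|^2}f$.

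Now take $d=1$ and $n=3$. Ask that $f$ vanish whenever one of $x_1,x_2,x_3$ equals $\pm\sqrt{2m}$, and that $\hat f$ vanish whenever one of $\xi_1,\xi_2,\xi_3,\xi_1+\xi_2+\xi_3$ does, for all large $m$. The graph is $\widetilde E_6$, so a nonzero Schwartz function of this kind exists. If we omit $\xi_1$, it can be chosen with Gaussian decay. If instead we add $\xi_1+\xi_2$, it must be zero.

\subsection{The proof of Theorem \ref{main}}
For uniqueness, we attach to a solution a convex function on the span of the $v_i$, which measures how far the solution extends in phase space. A sampling inequality (\S\ref{sampling}) forces this function to have a crease along each hyperplane $v_i^\perp$. It therefore stays convex along certain paths that bend at these hyperplanes (\S\ref{broken}). These paths are modelled on the broken lines of cluster theory, and the idea of convexity along them comes from \cite[\S8.1]{GHKK} and \cite{Ma}. Together with Heisenberg's inequality this gives the following statement, in which there is no integrality hypothesis.

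\begin{theorem}\label{general}
Let $v_1,\dots,v_r$ be nonzero vectors of $X$. If they admit a nonconstant closed broken line, then no nonzero solution has Gaussian decay.
\end{theorem}

For every graph that is not Dynkin we write down such a line. In case (c), one more hyperplane crosses it, and we use this to show that a Schwartz solution automatically has the decay needed.

For existence in case (b), we integrate Gaussians attached to the period matrices of a family of curves over a cycle of dimension $r-1$ (\S\ref{construction}). For $\widetilde A_1$ the curves are elliptic, and this is a contour integral of the kind used in \cite{RV, Vi}.

\subsection{Questions}
Theorem \ref{main} concerns uniqueness; it does not give an interpolation formula. In the affine case, what is the space of solutions that vanish on all nodes beyond a given one? The free group of \cite{GV} is the Artin group of type $\widetilde A_1$, so one may hope for an answer in terms of the cohomology of affine Artin groups with coefficients in $\mS^*$.

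We also do not know whether the new functions solve extremal problems, or what the full answer is when the $\omega(v_i,v_j)$ are not integers.

\section{The Weil representation}\label{weil}

The standard facts used in this section can be found in \cite{Fo}.

\subsection{Transvections}
A metaplectic operator fixing the vector $x_1\in X$ acts on each slice $\{x_1=\text{const}\}$ by an invertible operator that depends smoothly on the slice. Hence the order of vanishing on a node does not depend on the choice of $g$.

Each $v\in X$ acts on $\mS$ as a $d$-tuple of commuting self-adjoint operators, with $\xi_k$ acting as $\frac1{2\pi i}\nabla_{x_k}$. Put
\[ T_i=e^{\pi i|v_i|^2},\qquad b_{ij}=\omega(v_i,v_j),\qquad L=\operatorname{span}(v_1,\dots,v_r).\]
If $b_{ij}=0$, then $T_i$ and $T_j$ commute. If $b_{ij}=\pm1$, then $T_iT_jT_i$ sends $v_i$ to $\pm v_j$ and so conjugates $T_i$ to $T_j$. This is the braid relation $T_iT_jT_i=T_jT_iT_j$.

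A set $A$ of indices is \emph{commuting} if $b_{ij}=0$ for all $i,j\in A$. One metaplectic operator then makes all the $v_i$, $i\in A$, into position forms. We write $T^k=\prod_{i\in A}T_i^{k_i}$ and $\jk=1+|k|$ for $k\in\Z^A$.

\subsection{Wave packets}
A \emph{Gaussian} is a nonzero multiple of $e^{\pi iZ[x]}$, where $Z[x]=\sum Z_{kl}\,x_k\cdot x_l$ and $Z$ is symmetric with $\im Z>0$. The Weil representation permutes the Gaussians. Fix one of norm $1$ and call it $\phi$.

For $\zeta=(x,\xi)$ in the phase space $\mathrm{Hom}(X,\R^d)$, put $\psi_\zeta(y)=e^{2\pi i\xi\cdot y}\psi(y-x)$ and $Vf(\zeta)=\ip f{\phi_\zeta}$. Then $V$ is an $L^2$-isometry and $f=\int Vf(\zeta)\phi_\zeta\,d\zeta$. A function $f\in L^2$ is Schwartz exactly when all moments of $|Vf|^2$ are finite. For metaplectic $g$, the functions $g\psi_\zeta$ and $(g\psi)_{g\zeta}$ agree up to a unimodular constant.

Let $\pr:\mathrm{Hom}(X,\R^d)\to L^*$ be restriction to $L$ followed by the first coordinate of $\R^d$, and let $\mu_f=\pr_*(|Vf|^2d\zeta)$. The map $\pr$ is equivariant for the action
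\begin{equation}\label{action}
(T_iz)(p)=z(p)+\omega(v_i,p)\,z(v_i)\qquad(z\in L^*,\ p\in L).
\end{equation}
For $w\in L$, let $\hat w$ be the first of the $d$ operators attached to $w$. The law of $z(w)$ under $\mu_f$ is the spectral measure of $\hat w$ at $f$, convolved with a centred normal law. So there is a quadratic form $Q$ on $L$, independent of $f$, with
\begin{equation}\label{mgf}
\int e^{2z(w)}d\mu_f(z)=e^{2Q(w)}\|e^{\hat w}f\|^2 .
\end{equation}

\section{A sampling inequality in phase space}\label{sampling}

A function with many zeros cannot have a narrow band of frequencies. In this section we prove a form of this principle for the large-scale limit of the measures $\mu_f$.

\begin{definition}
Let $A$ be commuting. A compact set $S\subset L^*$ is \emph{$A$-wide} if for all $z\in S$ and $p\in L$,
\begin{equation}\label{wide}
\operatorname{diam}\{(T^kz)(p):k\in\Z^A,\ T^kz\in S\}\ \geq\ \sum_{i\in A}|\omega(v_i,p)\,z(v_i)|.
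\end{equation}
It is \emph{wide} if it is $A$-wide for every commuting $A$.
\end{definition}

\begin{prop}\label{nyquist}
Let $A$ be commuting. Let $f_j\in\mS$ be unit vectors that vanish, with multiplicity, on the nodes of the $v_i$, $i\in A$, for all $m\geq m_0$. Let $R_j\to\infty$, let $\log\epsilon_j=o(R_j^2)$, and put $\mu_j(U)=\mu_{f_j}(R_jU)$. Suppose that for some $B$ and every $M$,
\begin{equation}\label{tight}
\sup_{t\geq B}\,t^M\mu_j\{|z|\geq t\}=o(\epsilon_j).
\end{equation}
Let $S$ be the set of points with no neighbourhood $U$ such that $\mu_j(U)=o(\epsilon_j)$. Then $S$ is compact and $A$-wide.
\end{prop}

\begin{proof}
The set $S$ is closed and bounded, and a compact set disjoint from it has $\mu_j$-measure $o(\epsilon_j)$.

Suppose that \eqref{wide} fails for $z$ and $p$. Discard the indices that contribute zero on its right side. Replacing some $T_i$ by their inverses, we have
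\[ p_k:=(T^kz)(p)=z(p)+\sum k_ic_i,\qquad c_i>0 .\]
With $c=\sum c_i$, there is an open interval $(a,a+c)$ that contains $p_k$ whenever $T^kz\in S$. Let $K$ be the set of $k$ with $p_k\notin(a,a+c)$ whose entries are all $\geq0$ or all $\leq0$. Then
\begin{equation}\label{far}
\operatorname{dist}(T^kz,S)\gg\jk\qquad(k\in K).
\end{equation}

Applying a metaplectic operator to $f_j$ and $\phi$, we may assume that the $v_i$, $i\in A$, are position forms. Write $f=f_j$ and $R=R_j$, and fix a small $\delta>0$. Put $\psi(x)=\chi(x/\delta R)\phi(x)$, where $\chi$ is smooth, supported in the unit ball and equal to $1$ near $0$. We first show that
\begin{equation}\label{cone}
|\ip f{\psi_\zeta}|\leq2^{|A|}\sum_{k\in K}|\ip f{T^k\psi_\zeta}|\qquad\text{if }|R^{-1}\pr\zeta-z|\leq\delta .
\end{equation}

Let $e\in(\R^d)^n$ be the vector with $v(e)=(\omega(v,p),0,\dots,0)$ for all position forms $v$. Near the support of $\psi_\zeta$, the phase $\pm|v_i|^2$ of $T_i$ has derivative $2R(c_i+O(\delta))>0$ in the direction $e$. Almost every line in this direction misses the intersections of distinct nodes. On such a line $f$ vanishes, with multiplicity, at the zeros of $\prod(1-T_i^{-1})$. By the mean value theorem for divided differences, $u=f/\prod(1-T_i^{-1})$ is therefore essentially bounded on the support of $\psi_\zeta$.

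Put $\alpha_k=\ip f{T^k\psi_\zeta}$ and $\beta_k=\ip u{T^k\psi_\zeta}$, so that
\[ \alpha_k=\sum_{\nu\in\{0,1\}^A}(-1)^{\sum\nu_i}\beta_{k+\nu}.\]
Sum this over a large cube with a corner at $\nu$. The sum telescopes, and the other corners contribute $o(1)$ by the Riemann--Lebesgue lemma, because all the phases increase along $e$. With inequalities taken entrywise, we get
\[ \beta_\nu=\sum_{k\geq\nu}\alpha_k=(-1)^{|A|}\sum_{k\leq\nu-(1,\dots,1)}\alpha_k .\]
If $p_\nu\geq a+c$, every $k$ in the first sum lies in $K$. Otherwise every $k$ in the second has $p_k\leq p_\nu-c<a$, and so lies in $K$. This proves \eqref{cone}.

Next put $G_k=|V(T^k\psi)|$. By \S\ref{weil},
\begin{equation}\label{conv}
|\ip f{T^k\psi_\zeta}|\leq\int|Vf(T^k\zeta+\zeta')|\,G_k(\zeta')\,d\zeta'.
\end{equation}
The Schwartz seminorms of $\psi$ stay bounded as $R\to\infty$, so $\|G_k\|_1\ll\jk^C$. We claim that there are $C_1$, independent of $\delta$, and $c_\delta>0$ such that
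\begin{equation}\label{tail}
G_k(\zeta')\ll_Me^{-c_\delta R^2}|\zeta'|^{-M}\qquad\text{for }|\zeta'|\geq C_1\delta R\jk .
\end{equation}
Indeed, write $\zeta'=(x',\xi')$. In this range $G_k\ll|\zeta'|^{-2M}$. For $|x'|\geq|\xi'|$ this holds because $\psi$ is supported in $|x|\leq\delta R$. Otherwise we integrate by parts, using that the phase of $T^k$ has gradient $O(\delta R\jk)$ on that support. In the same range $G_k\ll e^{-2c_\delta R^2}$, because $\|\phi-\psi\|$ satisfies this bound and a Gaussian integral gives $|V(T^k\phi)(\zeta')|\leq\exp(-c'|\zeta'|^2/\jk^2)$. The geometric mean of the two bounds is \eqref{tail}.

Now take $L^2$-norms over the $\zeta$ allowed in \eqref{cone}, and use \eqref{conv}, \eqref{tail} and Minkowski's inequality. Replacing $\psi$ by $\phi$ on the left costs at most $\|\phi-\psi\|$. Since $T^k$ preserves measure, we obtain for closed balls $B(\cdot,\cdot)$
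\[ \mu_j(B(z,\delta))^{1/2}\ll\sum_{k\in K}\jk^C\mu_j\big(B(T^kz,C_2\delta\jk)\big)^{1/2}+e^{-c_\delta R_j^2},\]
with $C_2$ independent of $\delta$. For small $\delta$, the $k$th ball on the right is at distance $\gg\jk$ from $S$, by \eqref{far}. So each term is $o(\epsilon_j^{1/2})$, and by \eqref{tight} so is the sum. This contradicts $z\in S$.
\end{proof}

\section{Convexity along broken lines}\label{broken}

This section uses only convex geometry. We write $\partial H(w)\subset L^*$ for the subdifferential of a convex function $H$ on $L$. The derivative of $H$ at $w$ in the direction $p$ is the maximum of $z(p)$ over $z\in\partial H(w)$.

\subsection{Broken lines}
A \emph{broken line} is a continuous piecewise linear path $w(t)$ in $L$ with the following property. At each break there is a commuting set $A$ such that $\omega(v_i,w(t))=0$ for $i\in A$, and the incoming and outgoing velocities satisfy
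\begin{equation}\label{bend}
p^+=p^--\sum_{i\in A}\lambda_i\,\omega(v_i,p^-)\,v_i,\qquad0\leq\lambda_i\leq1 .
\end{equation}
It is \emph{closed} if it is periodic in $t$.

\begin{lemma}\label{convex}
Let $H:L\to\R$ be convex. Suppose that $\partial H(w)$ contains a nonempty $A$-wide set whenever $A$ is commuting and $\omega(v_i,w)=0$ for all $i\in A$. Then $H$ is convex along every broken line, and hence constant along every closed one.
\end{lemma}

\begin{proof}
At a break, take $z$ in such a set $S$, and let $O$ be the part of the orbit $\{T^kz\}$ lying in $S$. The values at the $v_i$, $i\in A$, are constant on $O$. By \eqref{bend} and \eqref{wide},
\[ \sup_{z'\in O}z'(p^+)\geq\sup_{z'\in O}z'(p^-)-\sum_{i\in A}|\omega(v_i,p^-)z(v_i)|\geq\inf_{z'\in O}z'(p^-).\]
So the right derivative of $H(w(t))$ is at least the left derivative.
\end{proof}

The lemma applies to the support function $H(w)=\max_{z\in S}z(w)$ of a nonempty wide set $S$. Indeed $T_i$ preserves $z(w)$ when $\omega(v_i,w)=0$, so $S\cap\partial H(w)$ is $A$-wide.

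\subsection{Closed broken lines}\label{closed}
A connected graph that is not Dynkin has an induced subgraph $\Delta'$ which is a multiple edge, a simple cycle, or an affine tree. Let $\sigma$ be the function of period $2$ with $\sigma(t)=|t|-\frac12$ on $[-1,1]$. It satisfies $\sigma(t+1)=-\sigma(t)$. We choose $h_j>0$ and $s_j\in\R/2\Z$ for $j\in\Delta'$ as follows.

\begin{itemize}
\item For an affine tree, $h$ is the positive solution of $2h_i=\sum_j|b_{ij}|h_j$. For a multiple edge, $h_j=1$. In both cases we take $s_j-s_i=\frac12$ whenever $b_{ij}>0$.
\item For a cycle $1,\dots,l$ with $l\geq3$, change the signs of the $v_j$ so that $b_{j,j+1}=1$ for $j<l$. This affects neither the nodes nor the $T_j$. Take $h_j=1$, and take $s_j=2j/l$ if $b_{l1}=1$ and $s_j=j/l$ if $b_{l1}=-1$.
\end{itemize}

In all cases $\sum_jb_{ij}h_j\sigma(s_i-s_j)=0$, and
\begin{equation}\label{signs}
b_{ij}\,\sigma'(s_i-s_j)=-|b_{ij}|\qquad\text{for adjacent }i,j\in\Delta'.
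\end{equation}
Define
\begin{equation}\label{loop}
w(t)=\sum_{j\in\Delta'}h_j\,\sigma(t-s_j)\,v_j .
\end{equation}
Indices whose $s_j$ agree modulo $1$ commute. At $t=s_i$ we have $\omega(v_i,w)=0$ and $\omega(v_i,\dot w)=-\sum_j|b_{ij}|h_j$, while the $i$th term of the velocity jumps by $2h_iv_i$. Since $w(t+1)=-w(t)$, the path \eqref{loop} is a nonconstant closed broken line. We have $\lambda_i=2/b$ for an edge of multiplicity $b$, and $\lambda_i=1$ whenever $\Delta'$ is affine.

\begin{lemma}\label{extra}
Suppose that $\Delta$ is neither Dynkin nor affine, and that all $|b_{ij}|\leq2$. Then we can choose an affine $\Delta'$, and a vertex outside it but adjacent to it, labelled $0$, with the following property: $\eta(t)=\omega(v_0,w(t))$ is nonzero at $t=s_j$ for every neighbour $j\in\Delta'$ of $0$.
\end{lemma}

\begin{proof}
In $\eta(s_j)=\sum_kb_{0k}h_k\sigma(s_j-s_k)$, the term $k=j$ is $-\frac12b_{0j}h_j$. We must prevent the other terms from cancelling it.

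If $\Delta$ has a double edge, take it for $\Delta'$; the other term vanishes. If $\Delta$ is a tree, there is no other term. Otherwise take a shortest cycle, of length $l$. For $l\geq5$, the vertex $0$ has only one neighbour on it. For $l=3$, the other terms total at most $\frac13$ in absolute value.

For $l=4$, the vertex $0$ has one neighbour or two opposite ones, say $1$ and $3$. Cancellation occurs only if $b_{41}=1$ and $b_{01}=b_{03}$. In that case the product of the signs around the cycle $0,1,2,3$ is $-1$. We use that cycle instead, with $4$ as the outside vertex.
\end{proof}

\subsection{Wide sets in case (c)}

\begin{prop}\label{nowide}
If $\Delta$ is connected and neither Dynkin nor affine, every wide set is contained in $\{0\}$.
\end{prop}

\begin{proof}
Let $S$ be wide and nonempty. Replacing it by $S\cup-S$, assume that it is symmetric, and let $H$ be its support function. Taking $A=\{j\}$ and $p=v_i$ in \eqref{wide} gives
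\[ 2H(v_i)\geq|b_{ij}|\,H(v_j).\]
As $\Delta$ is connected, it suffices to find one $i$ with $H(v_i)=0$. If some $|b_{ij}|\geq3$, this follows from the displayed inequality and its transpose. So we may take $w$, $v_0$ and $\eta$ from Lemma \ref{extra}.

By Lemma \ref{convex}, $H(w(t))$ is a constant $H_0$. Hence the face $F(t)=\partial H(w(t))$ of the convex hull of $S$ is constant on each open segment of the path, and is contained in the faces at the two ends. Also $F(t+1)=-F(t)$.

\emph{Step 1: at a break with commuting set $A$, the faces before and after satisfy $F^+=(\prod_{i\in A}T_i)F^-$.} Translate the incoming segment by $\epsilon q$, with $q\in L$, and bend it with $\lambda_i=1$ when it meets $v_i^\perp$, for each $i\in A$. These bends occur within time $O(\epsilon)$ of the original break. The result is a broken line with outgoing segment $w(t)+\epsilon q^+$, where
\[ q^+=q-\sum_{i\in A}\omega(v_i,q)v_i .\]
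Along it, $(H-H_0)/\epsilon$ is convex in $t$. As $\epsilon\downarrow0$, this function tends to the constant $\max_{F^-}z(q)$ before the break and to the constant $\max_{F^+}z(q^+)$ after it. Convexity forces the two constants to agree. Since $q$ is arbitrary, the claim follows from \eqref{action}.

\emph{Step 2: there is $\kappa\in\R$ with $\kappa\,\omega(\dot w(t),\cdot)\in F(t)$ on every open segment.} Transport by the $T_i$ through one unit of time, followed by $z\mapsto-z$, is a linear map of the compact convex set $F(t)$ to itself. It therefore has a fixed point. This gives a piecewise constant function $z(t)\in F(t)$ with $z(t+1)=-z(t)$, to whose jump at $s_i$ the index $i$ contributes $2y_i\,\omega(v_i,\cdot)$, where $2y_i=z(s_i\pm0)(v_i)$. Such a function is determined by its jumps, so
\[ z(t)=\sum_{j\in\Delta'}y_j\,\sigma'(t-s_j)\,\omega(v_j,\cdot).\]
Evaluating on $v_i$ at $t=s_i$ and using \eqref{signs}, we get $2y_i=\sum_j|b_{ij}|y_j$. The kernel of an affine Cartan matrix is one-dimensional, so $y=\kappa h$ for some $\kappa$.

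\emph{Step 3: the hyperplane $v_0^\perp$.} Since $\eta(t+1)=-\eta(t)$, the function $\eta$ has a zero $t_0$. By Lemma \ref{extra}, $\eta'(t_0)\neq0$, and the set $A$ of indices bending at $t_0$, which may be empty, contains no neighbour of $0$. Since $H$ is constant on the path, every $z\in F(t_0)$ satisfies $z(p^-)\geq0\geq z(p^+)$. Hence
\[ 0\leq z(p^-)\leq\sum_{i\in A}|\omega(v_i,p^-)z(v_i)| .\]
But $S\cap F(t_0)$ is $(A\cup\{0\})$-wide. Comparing with \eqref{wide} for $p=p^-$, we find that $z(v_0)=0$ on this set, and hence on its convex hull $F(t_0)$.

Applied to the point of Step 2, this gives $\kappa\,\eta'(t_0)=0$. So $\kappa=0$ and $H_0=0$. Because $S$ is symmetric, it then lies entirely in $F(t_0)$, and $H(v_0)=0$.
\end{proof}

\section{Proof of uniqueness}

We first show that Gaussian decay in the directions of $L$ is incompatible with a closed broken line. We then show that in case (c) this decay is automatic.

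\subsection{Solutions of Gaussian decay}

\begin{prop}\label{gauss}
Suppose that there is a nonconstant closed broken line. Let $f$ be a solution with $\mu_f\{|z|\geq R\}\ll e^{-cR^2}$ for some $c>0$. Then $f=0$.
\end{prop}

Each coordinate on phase space is distributed under $|Vf|^2$ as a marginal of $|f|^2$ or $|\hat f|^2$, convolved with a normal law. So the proposition implies Theorem \ref{general}. By \S\ref{closed}, it also implies the negative assertion of Theorem \ref{main}(b).

\begin{proof}
Suppose that $\|f\|=1$. For $w\in L$ put $\Phi(w)=\log\|e^{\hat w}f\|$. By \eqref{mgf}, $\Phi$ is smooth and $\Phi(w)=O(1+|w|^2)$. The function $|V(e^{\hat w}f)|$ is a constant multiple of a translate of $e^{(\pr\zeta)(w)}|Vf(\zeta)|$. So $e^{\hat w}f\in\mS$, by the Cauchy--Schwarz inequality.

The commutator of $\hat p$ and $\hat w$ is an imaginary scalar, so $\Phi(w+tp)=\log\|e^{t\hat p}e^{\hat w}f\|$. Thus $\partial_p^2\Phi(w)$ is twice the variance of $\hat p$ in the normalized state $e^{\hat w}f$. It follows that $\Phi$ is convex, and Heisenberg's inequality gives
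\begin{equation}\label{heis}
\partial_p^2\Phi\cdot\partial_q^2\Phi\ \geq\ \omega(p,q)^2/4\pi^2 .
\end{equation}
Choose $R_j\to\infty$ so that the convex functions $H_j(w)=R_j^{-2}\Phi(R_jw)$ converge locally uniformly, say to $H$. Each $H_j$ satisfies \eqref{heis}.

We check that Lemma \ref{convex} applies to $H$. Let $A$ be commuting with $\omega(v_i,w)=0$ for $i\in A$. We can make $w$ and these $v_i$ into position forms simultaneously. Hence the unit vectors $f_j$ proportional to $e^{R_j\hat w}f$ vanish on the same nodes of these $v_i$ as $f$ does. In the notation of Proposition \ref{nyquist}, \eqref{mgf} gives
\[ \int e^{2R_j^2z(p)}d\mu_j(z)=\exp\Big(2R_j^2\big(H_j(w+p)-H_j(w)+Q(p)\big)\Big).\]
By Markov's inequality, \eqref{tight} holds with $\epsilon_j=1$. The resulting $A$-wide set $S$ is nonempty, because the $\mu_j$ are probability measures. Each $z\in S$ satisfies $z(p)\leq H(w+p)-H(w)+Q(p)$ for all $p$. Replacing $p$ by $tp$ and letting $t\downarrow0$ shows that $S\subset\partial H(w)$.

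So $H$ is constant on the closed broken line. Take a segment adjacent to a true bend. Its direction $p$ satisfies $\omega(p,q)\neq0$ for some $q=v_i$. Let $w_0$ be its midpoint, and consider $H_j(w_0+tp+sq)$ for $|t|\leq2a$ and $|s|\leq2$, with $a$ small. These functions are uniformly Lipschitz. They differ from $H(w_0)$ by $O(|s|+\delta_j)$, where $0<\delta_j\to0$. By convexity in $t$,
\[ \int_{-a}^a\partial_t^2H_j\,dt\ll|s|+\delta_j .\]
Then \eqref{heis} and the Cauchy--Schwarz inequality give $\int_{-a}^a\partial_s^2H_j\,dt\gg(|s|+\delta_j)^{-1}$. Integrate over $|s|\leq1$. The left side stays bounded, by the Lipschitz bound, and the right side tends to infinity. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}(c)}
Let $f$ be a solution of norm $1$, and put $\tau(R)=\mu_f\{|z|\geq R\}$. This decays faster than any power of $R$. By \S\ref{closed} and Proposition \ref{gauss}, it is not $O(e^{-cR^2})$ for any $c>0$. So there are $\rho_j\geq j$ with $\tau(\rho_j)\geq e^{-\rho_j^2/j}$.

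Choose $R_j\geq\rho_j$ at which $R^j\tau(R)$ is at least half of its supremum on $[\rho_j,\infty)$, and put $\epsilon_j=\tau(R_j)$. Then
\[ \epsilon_j\geq\tfrac12(\rho_j/R_j)^je^{-\rho_j^2/j}\geq\tfrac12e^{-R_j-R_j^2/j},\qquad\tau(tR_j)\leq2t^{-j}\epsilon_j\quad(t\geq1).\]
So Proposition \ref{nyquist} applies with $f_j=f$ and $B=2$, for every commuting $A$, and the set $S$ is wide. The shell $1\leq|z|\leq2$ has $\mu_j$-measure $(1-o(1))\epsilon_j$, so it meets $S$. This contradicts Proposition \ref{nowide}. \qed

\section{Construction of solutions}\label{construction}

Let $W$ be the Coxeter group of $\Delta$, with length function $\ell$. In the Dynkin case we sum over $W$. In the affine case we integrate over a cycle in the space of regular $W$-orbits.

\subsection{Proof of Theorem \ref{main}(a)}
By the braid relations, the product $T_\gamma$ of the $T_i$ along a reduced word for $\gamma\in W$ depends only on $\gamma$. Since $W$ is finite,
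\[ f_t=\sum_{\gamma\in W}(-t)^{\ell(\gamma)}T_\gamma\phi \]
is a polynomial in $t$. (Sums of this shape occur in the Salvetti complex \cite{Sa}.) It is nonzero because $f_0=\phi$. Let $f$ be its first nonzero Taylor coefficient at $t=1$. This is a finite sum of Gaussians, so it has Gaussian decay.

Let $A$ be commuting. Summing over the cosets of the corresponding parabolic subgroup gives $f_t=\prod_{i\in A}(1-tT_i)\,u_t$, with $u_t$ a polynomial in $t$ with coefficients in $\mS$. The operator $\prod(1-T_i)$ is injective. Hence $f=\prod_{i\in A}(1-T_i)\,u$, where $u$ is the first nonzero Taylor coefficient of $u_t$ at $t=1$. So $f$ vanishes on all nodes, with multiplicity. \qed

\subsection{A family of curves}\label{curves}
From now on $\Delta$ is affine. The group $W$ acts on a Euclidean space $\fh$ of dimension $r-1$. Its mirrors are the hyperplanes $\alpha(\theta)\in\Z$, where $\alpha$ runs over the finite root system. Let $\mathcal A$ be the fundamental alcove, with walls $\alpha_i=0$ for $1\leq i\leq r$, and put
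\[ D(\theta)=\prod_{\alpha>0}\sin\pi\alpha(\theta).\]
The invariant trigonometric polynomials identify $\fh_\C/W$ with $\C^{r-1}$. We need a family of affine curves $C_\theta$ over this space. In type $\widetilde A_{r-1}$, where $\sum\theta_k=0$, take
\begin{equation}\label{typeA}
y^2=x^\kappa\prod_{k=1}^r(x-e^{2\pi i\theta_k}),\qquad x\neq0,
\end{equation}
with $\kappa\in\{0,1\}$ to be chosen. In the other types take
\begin{equation}\label{typeDE}
P_1(x)+P_2(y)=\tfrac14(xy-a)^2 .
\end{equation}
Here $P_1,P_2$ are monic of degrees $e_1,e_2$, with $P_2(0)=0$, and $(e_1,e_2)$ is $(2,l-2)$ for $\widetilde D_l$ and $(3,l-3)$ for $\widetilde E_l$.

We use the following known result. \emph{There is a polynomial isomorphism from $\fh_\C/W$ to the space of coefficients $(P_1,P_2,a)$, under which the mirrors correspond exactly to the singular curves.} To extract it from the literature, note that \eqref{typeDE} arises by completing the square in $u$ in $P_1(x)+P_2(y)+u^2+au-xyu$. Rossi \cite{Ro} (see also \cite{IST}) identifies the Frobenius manifold of these polynomials, with the coefficient of $xyu$ allowed to vary, with the orbit space of Dubrovin and Zhang \cite{DZ}. The identification is weighted homogeneous and preserves the discriminants, and we restrict it to a slice on which that coefficient is fixed.

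\begin{lemma}\label{family}
The family $C_\theta$ has the following properties.
\begin{itemize}
\item[(i)] Over a general point of a mirror, $C_\theta$ has a single node, and the local monodromy in $\fh_\C/W$ is the Dehn twist about its vanishing cycle.
\item[(ii)] The points at infinity of the completed curve $\overline C_\theta$ form a fixed finite set. They have local coordinates, holomorphic on $\fh_\C/W$, which are valid on disjoint discs of radius $e^{-C(1+|\im\theta|)}$.
\item[(iii)] For $\theta\in\mathcal A$, the vanishing cycles $c_1,\dots,c_r$ of the walls are linearly independent in $H_1(C_\theta,\R)$. With the loops around the points at infinity, they span this space. For suitable orientations and suitable $\kappa$, their intersection numbers are $c_i\cdot c_j=b_{ij}$.
\end{itemize}
\end{lemma}

\begin{proof}
For \eqref{typeA}, (i) is the collision of two branch points. Part (ii) holds because the leading and constant coefficients of the product are fixed, and the others are $O(e^{C|\im\theta|})$. For $\theta\in\mathcal A$, the curve retracts onto the preimage of the unit circle, a graph with $r$ vertices and $2r$ edges. The cycle $c_i$ is the preimage of the arc between two consecutive branch points. So the $c_i$ form a basis of the kernel of $H_1(C_\theta)\to H_1(\C^\times)$, and consecutive ones cross once at each common branch point. Changing $\kappa$ exchanges the sheets across a ray, which reverses exactly one of these crossings. So both possible products of signs occur, and (iii) follows.

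For \eqref{typeDE}, the constant and linear terms of the equation are arbitrary. A general such polynomial is a Morse function with distinct critical values, which gives (i). The outer edges of the Newton polygon carry the fixed polynomials $x^{e_1}-\frac14x^2y^2$ and $y^{e_2}-\frac14x^2y^2$. Along the first edge, the substitution $x=t^{-2}$, $y=t^{2-e_1}y'$ turns the equation into $y'^2=4+O(t)$. The error is a polynomial in $t,y'$ with coefficients $O(e^{C|\im\theta|})$. The local coordinate is $t$ for odd $e_1$ and $t^2$ for even $e_1$. The second edge is symmetric, and (ii) follows from the implicit function theorem.

The polynomial is convenient and nondegenerate at infinity, with Newton number $e_1+e_2+1=r$. By \cite{Br}, its smooth fibre is connected, and its first homology has rank $r$ and is spanned by vanishing cycles. The loops around the $r$ walls generate the fundamental group of the regular part of $\fh_\C/W$, and satisfy the braid relations of $\Delta$ \cite{Ng}. The discriminant is irreducible, so up to sign every vanishing cycle is a monodromy translate of $c_1$. It therefore lies in the span of the $c_i$, which must then be a basis. For transvections along independent vectors, the braid relations force $|c_i\cdot c_j|=|b_{ij}|$. Since $\Delta$ is a tree, the orientations can be chosen to match the signs.
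\end{proof}

\subsection{Gaussians attached to the curves}
Glue a fixed copy of $\mathbf P^1$ to $\overline C_\theta$ at its points at infinity, and open all these nodes with the same plumbing parameter $\epsilon$. By Lemma \ref{family}(ii), for $\theta$ off the mirrors this gives a compact Riemann surface $\Sigma$ whenever $0<|\epsilon|\leq e^{-C(1+|\im\theta|)}$.

We first solve the problem for the vectors $c_i$ in the symplectic space $X'=H_1(\Sigma,\R)$. Let $Y\subset X'$ be the span of the necks, so that $Y^\perp=H_1(C_\theta,\R)$. Choose an integral symplectic basis $(\mathsf a_k,\mathsf b_k)$ in which the last few $\mathsf a_k$ span $Y$, and identify it with $(x_k,\xi_k)$. Let $N[x]$ be the sum of $|y(x)|^2$ over the necks $y$.

By \cite[Ch.~III]{Fa}, the period matrix of $\Sigma$ is $\frac{\log\epsilon}{2\pi i}N$ plus a matrix that is holomorphic in $(\theta,\epsilon)$ across $\epsilon=0$. Let $Z(\theta)$ be the value of the latter matrix at $\epsilon=0$. Averaging over the largest circle in $\epsilon$ gives
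\begin{equation}\label{positive}
\im Z(\theta)+C(1+|\im\theta|)N>0 .
\end{equation}

The determinant of the Hodge bundle of $\overline C_\theta$ extends over the one-nodal curves. It is an algebraic line bundle on an open subset of $\C^{r-1}$, so it has a nowhere vanishing algebraic section $\Omega$. Let $J(\theta)$ be the determinant of the $\mathsf a$-periods of $\Omega$ on $\overline C_\theta$, and put
\[ \phi_\theta(x)=J(\theta)^{-d/2}e^{\pi iZ(\theta)[x]} .\]
We take a continuous branch on the set of $\theta$ off the mirrors with $\re\theta\in\overline{\mathcal A}$. This set is star-shaped about any point of $\mathcal A$.

A change of basis that fixes the necks commutes with adding multiples of $N$ to $Z$, and multiplies $J$ by the usual automorphy factor. By the transformation law for Gaussians, it therefore acts on $\phi_\theta$ by the corresponding metaplectic operator. This operator commutes with multiplication by functions of $N[x]$.

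Fix $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$. For $c>0$, let $\mathcal R_c$ be the set of $\theta$ with $\re\theta\in\overline{\mathcal A}$ that lie at distance at least $c$ from the mirrors.

\begin{lemma}\label{growth}
There is a constant $C$ such that every Schwartz seminorm of $\chi(N[x])\phi_\theta(x)$ is $O(e^{C|\theta|})$ on $\mathcal R_c$.
\end{lemma}

The point is that $C$ does not depend on the seminorm.

\begin{proof}
Write $\im\theta=\sum y_k\varpi_k$ with $y_k\geq0$, where the $\varpi_k$ are the fundamental coweights of a suitable Weyl chamber. Let $I=\{k:y_k\geq1\}$. For $\tau_k$ in the upper half-plane, put
\[ \theta(\tau)=\theta+\sum_{k\in I}(\tau_k-iy_k)\varpi_k .\]
A root that vanishes on all $\varpi_k$, $k\in I$, is constant on this family. Any other root has imaginary part at least $\min\im\tau_k$ in absolute value. So $\theta(\tau)$ avoids the mirrors, and $\theta(i,\dots,i)$ stays in a compact set off the mirrors as $\theta$ ranges over $\mathcal R_c$.

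Continue $Z$ analytically along this family. By \eqref{positive}, for large $C'$,
\[ \tau\longmapsto Z(\theta(\tau))+C'\Big(i+\sum_{k\in I}\tau_k\Big)N \]
is a holomorphic map to the Siegel upper half-space. By the Schwarz lemma, its values at $(i,\dots,i)$ and at $(iy_k)$ are at distance $O(\log(2+|\theta|))$. Thus, for some $\beta=O(1+|\theta|)$, the matrix $\widetilde Z=Z(\theta)+i\beta N$ satisfies
\[ \|\widetilde Z\|+\|(\im\widetilde Z)^{-1}\|\ll(1+|\theta|)^{O(1)}.\]
Hence each seminorm of $e^{\pi i\widetilde Z[x]}$ grows polynomially in $\theta$. Each derivative of the remaining factor $\chi(N[x])e^{\pi\beta N[x]}$ is bounded by a polynomial in $\beta$ times a fixed power of $e^\beta$.

Finally, the squared Hodge norm of $\Omega$ is a constant times $|J|^2\det\im Z^0$, where the period matrix $Z^0$ of $\overline C_\theta$ is a block of $\widetilde Z$. The Hodge norm of a nowhere vanishing algebraic section and its inverse have moderate growth \cite{Sc}. Therefore $|J|^{-1}\ll e^{C|\theta|}$ on $\mathcal R_c$.
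\end{proof}

\subsection{The integral}
Let $\theta_0$ be the point of $\mathcal A$ at which $D$ is largest. We have $|D(\theta)|\gg e^{c'|\theta|}$ on $\mathcal R_c$. So by Lemma \ref{growth}, for all large odd $M$,
\begin{equation}\label{magic}
F(x)=\chi(N[x])\int_{\theta_0+i\fh}\frac{\phi_\theta(x)}{D(\theta)^M}\,d\theta
\end{equation}
is a Schwartz function.

\begin{prop}\label{integral}
For large odd $M$, we have $F(0)\neq0$, and $F$ vanishes on the $m$th node of every $c_i$ whenever $2m\geq M$.
\end{prop}

\begin{proof}
The function $\log D$ is strictly concave on $\mathcal A$, with a nondegenerate critical point at $\theta_0$. On $\theta_0+i\fh$, the function $|D|$ has its only minimum at $\theta_0$, because $|\sin(a+ib)|^2=\sin^2a+\sinh^2b$. By Laplace's method, $M^{(r-1)/2}D(\theta_0)^MF(0)$ tends to a nonzero multiple of $J(\theta_0)^{-d/2}$.

Fix $i$. The class $c_i$ is represented by a simple closed curve that does not separate $\overline C_\theta$, since it pairs nontrivially with some $c_j$. So we may change basis, keeping the necks fixed, to arrange that $\mathsf a_1=c_i$.

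Let $\rho_i$ be the reflection in the $i$th wall, and let $U$ be the tube over the interior of the convex set $\overline{\mathcal A}\cup\rho_i\overline{\mathcal A}$. It meets only the mirror $\alpha_i=0$. The family descends to $U/\rho_i$, where the discriminant has equation $\alpha_i^2=0$. By Lemma \ref{family}(i) and the degeneration of periods at a node \cite[Ch.~III]{Fa},
\[ Z(\theta)[x]=\frac{\log\alpha_i(\theta)}{\pi i}\,|x_1|^2+Z'(\theta)[x],\]
where $Z'$ and $J^{\pm1}$ are $\rho_i$-invariant and holomorphic on $U$ outside codimension two. By Hartogs' theorem they are holomorphic on $U$. The square root of $J$ is also holomorphic and invariant, because $U$ is convex and $\rho_i$ has fixed points in it.

Now suppose that $|x_1|^2=2m\geq M$. Then $\phi_\theta(x)$ is $\alpha_i^{2m}$ times an invariant holomorphic function of $\theta$. So the integrand of \eqref{magic} is holomorphic on $U$ and odd under $\rho_i$. Integrate first in the direction perpendicular to the mirror, that is, over the line $\re\alpha_i=\alpha_i(\theta_0)$ in the $\alpha_i$-plane. The part of the strip $0\leq\re\alpha_i\leq\alpha_i(\theta_0)$ with $|\im\alpha_i|\geq1$ lies in a fixed $\mathcal R_c$, where the integrand decays exponentially. We may therefore move the line to $\re\alpha_i=0$, and there the integral of an odd function vanishes.
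\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}(b)}
It remains to pass from the $c_i$ to the $v_i$, which may be linearly dependent. By Lemma \ref{family}(iii), $c_i\mapsto v_i$ defines a linear map from the span of the $c_i$ onto $L$ that preserves the skew forms. Its kernel $K$ is orthogonal to the $c_i$ and to $Y$. So it is orthogonal to $Y^\perp$, and $K\subset Y$.

Restrict $F$ to the subspace on which the position forms in $K$ vanish. The result $f$ is a Schwartz function in the Weil representation of $K^\perp/K$, and $f(0)\neq0$. This symplectic space contains a copy of $L$ in which $c_i$ becomes $v_i$. Restriction intertwines the metaplectic operators that fix $Y$.

Consider any set of proportional $v_i$. The corresponding $c_i$ span an isotropic subspace together with $Y$, so one such operator makes them all into position forms. They are independent, so their nodes meet transversally. By Proposition \ref{integral}, the transform of $F$ is locally divisible by the product of the equations of these nodes, for $2m\geq M$. The same then holds for its restriction. Thus $f$ is a solution, with the required multiplicities.

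By Witt's theorem, the smaller of $K^\perp/K$ and $X$ is a symplectic summand of the larger, compatibly with the two copies of $L$. The nodes do not involve the additional variables. We pass to $X$ either by multiplying $f$ by a Gaussian in these variables, or by fixing them at a value where $f$ is not identically zero. This gives a nonzero solution in $\mS$. \qed

\end{document}
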